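\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand\Z{\mathbb{Z}}
\newcommand\R{\mathbb{R}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\begin{document}

\title{The Large Scale Geometry of the Higman Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the quasi-isometries of Higman's group. Each is a bounded distance from a left translation composed with a cyclic permutation of the generators. As a consequence, Higman's group is the only torsion-free group in its quasi-isometry class. The method applies to all generalized Higman groups on at least four generators. We classify these groups up to quasi-isometry, compute their quasi-isometry groups, and prove that they are quasi-isometrically rigid.
\end{abstract}

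\maketitle

\section{Introduction}

This paper concerns the quasi-isometries of Higman's group
$$\langle a_1,a_2,a_3,a_4 \mid a_ia_{i+1}a_i^{-1}=a_{i+1}^2,\ i\in\Z/4\rangle ,$$
introduced in \cite{Hi} as an infinite, finitely presented group with no nontrivial finite quotient. It is assembled from four copies of the Baumslag-Solitar group $BS(1,2)$, arranged in a cycle so that the stable letter of each copy is the distorted generator of the one before.

The same construction can be made with longer cycles and other Baumslag-Solitar groups. For $k\geq 4$, a {\em generalized Higman group} is a group
$$H=\langle a_i,\ i\in\Z/k \mid a_ia_{i+1}^{m_i}a_i^{-1}=a_{i+1}^{n_i}\rangle ,$$
where $m_i$ and $n_i$ are nonzero and $|m_i|\neq|n_i|$. After inverting some generators and relations we may, and always will, assume that $0<m_i<|n_i|$. We write $B_i=\langle a_i,a_{i+1}\rangle$.

These groups are known to be rigid in other senses. Martin \cite{Mt} used the action of Higman's group on a CAT(0) square complex to compute its automorphism group and to show that it is co-Hopfian. Horbez and Huang \cite{HH} proved that generalized Higman groups with $k\geq5$ are superrigid for measure equivalence, and that their Cayley graphs are rigid. A quasi-isometry between nonamenable groups need not come from a measure equivalence, and to our knowledge quasi-isometric rigidity has remained open for every $k$. We prove it for all $k\geq 4$.

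The pieces $B_i$ are themselves very flexible. Farb and Mosher \cite{FM} showed that $BS(1,n)$ has an infinite dimensional quasi-isometry group, and Whyte \cite{W} showed that the groups $BS(m,n)$ with $1<m<n$ are all quasi-isometric. Both results begin by proving that quasi-isometries preserve horocycles, the cosets of a commensurated cyclic subgroup. Margolis \cite{Mg2} has extended this to a large class of commensurated subgroups. None of this applies directly to $H$, in which the subgroups $\langle a_i\rangle$ are not commensurated and the subgroups $B_i$ are distorted.

Our starting point is the proof of horocycle preservation given by Taback and Whyte \cite[Lemmas 4.1 and 4.2]{TW}, which builds on \cite{W}. They push forward the fundamental class of a hyperplane. The result is a cycle of top dimension, so it has a well defined support, and in their model space its coefficients must be constant along horocycles. In the Cayley complex of $H$ every edge is a branching edge, and the coefficients need not be constant. We measure this failure, and show that it is too rare to have any effect.

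\subsection{Statement of Results}

Let $H$ and $H'$ be generalized Higman groups, with the data of $H'$ marked by primes. Let $\Sigma$ be the group of $s\in\Z/k$ such that $(m_{i+s},n_{i+s})=(m_i,n_i)$ for all $i$. It acts on $H$ by $a_i\mapsto a_{i+s}$, and $H\rtimes\Sigma$ acts on $H$ by isometries, with $H$ acting by left translation.

\begin{theorem}[Quasi-isometry classification]\label{thm:class}
The groups $H$ and $H'$ are quasi-isometric iff $k=k'$ and there is an $s$ with $(m_i,n_i)=(m'_{i+s},n'_{i+s})$ for all $i$.
\end{theorem}

\begin{theorem}[Quasi-isometry group]\label{thm:QI}
The natural map $H\rtimes\Sigma\to QI(H)$ is an isomorphism. The distance from a quasi-isometry of $H$ to the corresponding isometry is bounded in terms of its quasi-isometry constants.
\end{theorem}

\begin{theorem}[Rigidity]\label{thm:rigid}
If a finitely generated group $\Gamma$ is quasi-isometric to $H$, then there is a homomorphism $\Gamma\to H\rtimes\Sigma$ with finite kernel and finite index image.

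Suppose moreover that $(m_i,n_i)=(1,2)$ for all $i$, as in Higman's group. Then $\Gamma$ has a normal subgroup $E\times H$ of index dividing $k$, with $E$ finite. If $\Gamma$ is torsion-free, then $\Gamma\cong H$.
\end{theorem}

These results follow from two theorems about coarse embeddings. Call a coset $gB_i$ a {\em block}, and call the cosets of $\langle a_{i+1}\rangle$ contained in it its {\em horocycles}. A constant is {\em uniform} if it depends only on the groups involved and on the control of the map, as defined in \S\ref{sec:prelim}.

\begin{theorem}[Baumslag-Solitar subspaces]\label{thm:blocks}
Let $B=\langle a,b\mid ab^ma^{-1}=b^n\rangle$ with $0<m<|n|$, and let $f:B\to H$ be a coarse embedding. There is a unique block $v$ whose horocycles are at finite Hausdorff distance from $f(\langle b\rangle)$, and $f(B)$ lies in a uniform neighborhood of $v$.
\end{theorem}

\begin{theorem}[Coarse embeddings]\label{thm:embed}
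If $f:H\to H'$ is a coarse embedding, then $k'$ divides $k$. If $k=k'$, then $f$ is a uniform distance from a map $g\mapsto g_0\,\iota(g)$, where $\iota$ is an injective homomorphism satisfying
$$\iota(a_i)=(a'_{i+s})^{p_i},\qquad n_i/m_i=(n'_{i+s}/m'_{i+s})^{p_i}$$
for some $s$ and some positive integers $p_i$. In particular, every coarse embedding of $H$ in itself is a quasi-isometry.
\end{theorem}

\subsection{Outline of the Proofs}

Most of the work is in theorem \ref{thm:blocks}. Let $f:B\to H$ be a coarse embedding, and push the hyperplanes of $B$ forward to $2$-cycles in the Cayley complex of $H$.

\begin{itemize}
\item {\bf Without corners, horocycles are preserved.} Each $2$-cycle has a set of {\em corners}, which are the points where the seams between its pieces in different blocks turn. If the images of the hyperplanes have no corners, their coefficients are constant along horocycles and they lie in a single block. By compactness, each point of $B$ far from the corners is labeled by a block.

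\item {\bf Corners are sparse.} The corners of a finite chain form a $2$-chain in a CAT(0) complex, so their number is at most quadratic in the length of the boundary. A horocyclic segment of length $W$ lies inside a disk of perimeter $O(\log W)$. It therefore passes near only $O(\log^2W)$ corners.

\item {\bf The label does not change.} Two blocks coarsely intersect in at most a line. This forces a change of label along a horocycle to split into two changes a bounded distance further down. Iterating produces too many corners.

\item {\bf The cycle of blocks is rigid.} A coarse embedding $H\to H'$ now induces a map of polygonal complexes. Each generator is the stable letter of one block and the distorted generator of another, and comparing the two roles shows that the map is algebraic.
\end{itemize}

The overall plan, to recognize the vertex groups and then prove a combinatorial rigidity statement, is the one followed in \cite{Mt} and \cite{HH}.

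\section{Preliminaries}\label{sec:prelim}

\subsection{Definitions and Notation}

Finitely generated groups carry left invariant word metrics. A map $f$ between such groups is a {\em coarse embedding} if
$$\eta(d(x,y))\leq d(f(x),f(y))\leq L\,d(x,y)$$
for a constant $L$ and a nondecreasing function $\eta$ tending to infinity. The pair $(L,\eta)$ is its {\em control}. It is a {\em quasi-isometry} if, in addition, its image is coarsely dense. The group $QI(H)$ consists of the self quasi-isometries of $H$ modulo bounded distance.

The inclusion of a finitely generated subgroup is a coarse embedding. By the intermediate value theorem, a coarse embedding $\Z\to\Z$ is a quasi-isometry with uniform constants.

We write $N_r(A)$ for the $r$-neighborhood of $A$, and call two sets {\em parallel} if they are at finite Hausdorff distance. Constants implicit in $O(\cdot)$ are uniform. Chains are cellular, have coefficients in $\Z/2$, and may be infinite. The number of cells in a finite chain $z$ is $|z|$.

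We need the following standard fact.

\begin{lemma}\label{lem:cosets}
Let $A_1,\dots,A_l$ be left cosets of subgroups of a finitely generated group, and let $S$ be the intersection of their stabilizers. Then $\bigcap_i N_r(A_i)$ lies in a finite neighborhood of $S$.
\end{lemma}

\begin{proof}
For each $y$ in the intersection choose $w_i$ of length at most $r$ with $yw_i\in A_i$. If $y$ and $y'$ give the same tuple $(w_i)$, then $y'y^{-1}\in S$. So the intersection lies in finitely many cosets $Sy$.
\end{proof}

\subsection{Previous results}

The group $H$ is the fundamental group of a $k$-gon of groups, with vertex groups $BS(m_i,n_i)$, infinite cyclic edge groups and trivial face group. The two edge groups at a vertex intersect trivially, so each local link is a bipartite graph without double edges. With right angles at the vertices, the polygon of groups is therefore nonpositively curved. The developability theorem gives the following description, which is the basis of \cite{Mt} and \cite{HH}.

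\begin{theorem}[{\cite[Theorem II.12.28]{BH}}]\label{thm:X}
Each $B_i$ is isomorphic to $BS(m_i,n_i)$ in the obvious way. Let $X$ be the complex with a vertex for each coset $gB_i$, an edge from $gB_i$ to $gB_{i-1}$ for each coset $g\langle a_i\rangle$, and a face with vertices $gB_1,\dots,gB_k$ for each $g\in H$. Make each face a regular right-angled polygon, Euclidean if $k=4$ and hyperbolic otherwise. Then $X$ is CAT(0), and its vertex links have girth at least $4$.
\end{theorem}

We use three consequences.

First, $X$ is a contractible $2$-complex, so a finite $1$-cycle bounds exactly one finite $2$-chain. In a minimal disk diagram over $X$, all faces and interior vertices have degree at least $4$, so the area is at most quadratic in the perimeter \cite[\S V.6]{LS}. Since a finite $1$-cycle is a sum of edge-disjoint loops, every finite $2$-chain $y$ in $X$ satisfies
\begin{equation}\label{eq:iso}
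|y|=O(|\partial y|^2).
\end{equation}

Second, edges of $X$ are geodesics, so at most one edge joins two vertices.

Third, $H$ preserves the types of cells and acts freely on faces. Fixed sets are convex, so the fixed set of a nontrivial subgroup is a connected subgraph of the $1$-skeleton, possibly empty.

\section{The Geometric Models}

\subsection{The geometric model of $BS(m,n)$}

Let $B=\langle a,b\mid ab^ma^{-1}=b^n\rangle$ with $0<m<|n|$, and put $\kappa=|n|/m>1$. The {\em height} is the homomorphism $h:B\to\Z$ with $h(a)=1$ and $h(b)=0$. Cosets of $\langle b\rangle$ are {\em horocycles}, and cosets of $\langle a\rangle$ are {\em vertical lines}. Any two horocycles are parallel. They are the vertices of the Bass-Serre tree $T$, in which each vertex has $|n|\geq2$ neighbors above it and $m$ below.

Let $B$ act on $\R$ by $b(x)=x+1$ and $a(x)=nx/m$. This action and the height show that
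\begin{equation}\label{eq:affine}
a^Pb^E=b^{E'}a^{P'}\quad\Longrightarrow\quad P=P'\ \text{ and }\ E'=(n/m)^PE .
\end{equation}
For $P\neq0$, the centralizer of $a^P$ is $\langle a\rangle$. Indeed, a centralizing element preserves the axis of $a$ in $T$, so it has the form $b^Ea^j$, and \eqref{eq:affine} gives $E=0$.

The map $g\mapsto(g\langle b\rangle,g(0))$ identifies the Cayley complex $Y_B$ with $T\times\R$. The $2$-cells over an edge of $T$ form a {\em strip}. Consecutive cells of a strip share an $a$-edge, and no other $2$-cell of $Y_B$ contains that edge. A bi-infinite geodesic $\gamma$ in $T$ determines a {\em hyperplane} $Q_\gamma=\gamma\times\R$. We identify it with its fundamental class, the sum of its $2$-cells.

Consecutive points of a horocycle $t$ have real coordinates differing by $\kappa^{h(t)}$. Accordingly, the {\em width} at $t$ of an interval $I\subset\R$ is its length divided by $\kappa^{h(t)}$. Let $p(t,x)$ be the point of $t$ with the largest real coordinate not exceeding $x$. There is a constant $D_0\geq1$ such that $d(p(t,x),p(t',x))\leq D_0$ whenever $t$ and $t'$ are adjacent.

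\subsection{The geometric model of $H$}

Let $Y$ be the Cayley complex of $H$. Each block $v$ spans a subcomplex $Y_v$ of the kind just described, and each $2$-cell of $Y$ lies in exactly one of these.

A {\em line} is a coset $g\langle a_i\rangle$. It is a vertical line of $gB_i$ and a horocycle of $gB_{i-1}$. We write $v\to u$ if some vertical line of $v$ is a horocycle of $u$. Thus the blocks, lines and points of $H$ are the vertices, directed edges and faces of $X$.

An element of $B_{i-1}\cap B_i$ fixes the edge joining these two vertices, so
\begin{equation}\label{eq:int}
B_{i-1}\cap B_i=\langle a_i\rangle\qquad\text{and}\qquad \textstyle\bigcap_iB_i=\{1\}.
\end{equation}

The next lemma is a coarse form of the description of fixed sets in $X$ used in \cite{Mt} and \cite{HH}.

\begin{lemma}[Coarse intersections]\label{lem:int}\
\begin{enumerate}
\item Let $\lambda$ be a horocycle of a block $u$, and suppose that infinitely many points of $\lambda$ lie in $N_r(A)$. If $A$ is a line, then it is a horocycle of $u$. If $A$ is a block, then $A=u$ or $A\to u$.
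\item For every $r$ there is an $r'$ such that, for any distinct blocks $v$ and $w$, the set $N_r(v)\cap N_r(w)$ lies in the $r'$-neighborhood of a line.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) By lemma \ref{lem:cosets}, some $g\neq1$ stabilizes both $\lambda$ and $A$. In the stabilizer of $u$ the element $g$ has height zero, so it stabilizes no vertical line of $u$.

Suppose that $g$ stabilizes a horocycle $\lambda'$ of $u$, and let $v$ be the block in which $\lambda'$ is vertical. In the stabilizer of $v$, the element $g$ is conjugate to a nonzero power of the stable letter. It has nonzero height, so it stabilizes no horocycle of $v$. By the computation of centralizers above, it stabilizes no vertical line of $v$ except $\lambda'$.

The fixed set of $g$ in $X$ is connected, so it consists of edges $v\to u$ and their endpoints. It contains $A$, which proves (1).

(2) Up to translation, only finitely many pairs $v,w$ have $N_r(v)\cap N_r(w)\neq\emptyset$. For each pair, the common stabilizer is trivial or fixes an edge of $X$. In either case it lies in a finite neighborhood of a line, and lemma \ref{lem:cosets} applies.
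\end{proof}

\begin{lemma}\label{lem:face}
An embedded edge loop of length $k$ in $X$ bounds a unique face.
\end{lemma}

\begin{proof}
A minimal diagram for the loop is a disk with $N\geq1$ faces. Let $d_1,\dots,d_k\geq 1$ be the numbers of face angles at its boundary vertices. Interior vertices have degree at least $4$, so the Gauss-Bonnet formula gives
$$\textstyle\sum_j(2-d_j)\geq4+(k-4)N\geq k.$$
Hence every $d_j$ equals $1$, and the disk is a single face. It is unique because fillings in $X$ are unique.
\end{proof}

\subsection{Corners}

Let $z$ be a $2$-chain in $Y$, and let $z_v$ be its part in $Y_v$. For an edge $e$ of $Y$, let $\varphi_e(z)$ be the coefficient of $e$ in $\partial z_v$, where $v$ is the block in which $e$ is vertical. This is the sum of the coefficients of the two cells of $Y_v$ containing $e$. So $\varphi_e(z)$ records the failure of $z$ to be constant along the strip through $e$.

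For $g\in H$, put $\mu_{g,i}(z)=\varphi_e(z)+\varphi_{e'}(z)$, where $e$ and $e'$ are the two $a_i$-edges at $g$. Write $\mu_g=\mu_{g,1}$, and call $g$ a {\em corner} of $z$ if $\mu_g(z)=1$.

\begin{lemma}[Counting corners]\label{lem:corners}\
\begin{enumerate}
\item If no edge of $\partial z$ contains $g$, then $\mu_{g,i}(z)$ is independent of $i$.
\item A finite chain $z$ has $O(|\partial z|^2)$ corners.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $v=gB_i$. The complex $Y_v$ has four edges at $g$. On an $a_i$-edge $e$, the coefficient of $\partial z_v$ is $\varphi_e(z)$ by definition. The same holds on an $a_{i+1}$-edge $e$, because $e$ lies in exactly two blocks and does not occur in $\partial z$. Evaluating $\partial\partial z_v=0$ at $g$ gives $\mu_{g,i}(z)=\mu_{g,i+1}(z)$.

(2) Regard the set of corners as a finite $2$-chain $y$ in $X$. The coefficient of a line $\lambda$ in $\partial y$ is $\sum_{g\in\lambda}\mu_g(z)$. Suppose that $\lambda$ is a coset of $\langle a_i\rangle$ disjoint from the edges of $\partial z$. By (1) the coefficient equals $\sum_{g\in\lambda}\mu_{g,i}(z)$. This is zero, since each edge of $\lambda$ contributes twice. Thus $|\partial y|\leq2k|\partial z|$, and \eqref{eq:iso} completes the proof.
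\end{proof}

\section{The Structure of Quasi-Isometries}

A quasi-isometry between generalized Higman groups restricts to a coarse embedding of each block. We therefore begin with an arbitrary coarse embedding $f:B\to H$, with control $(L,\eta)$.

\subsection{Images of hyperplanes}

Since $Y$ is simply connected and cocompact, $f$ extends to a chain map $f_*$ from $Y_B$ to $Y$ which sends each cell to a finite chain uniformly close to the images of its vertices. Since $f$ is proper, $f_*$ is also defined on infinite chains.

For a $2$-cell $c$, an edge $e$ and a vertex $g$ of $Y$, define functions of the geodesic $\gamma$ by
$$\chi_c(\gamma)=\text{the coefficient of $c$ in $f_*Q_\gamma$},$$
$$\psi_e(\gamma)=\varphi_e(f_*Q_\gamma),\qquad \nu_g(\gamma)=\mu_g(f_*Q_\gamma).$$
Call $c$ {\em active} if $\chi_c$ is not identically zero. Call $g$ a {\em corner of $f$} if $\nu_g$ is not identically zero.

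These functions vanish unless $c$, $e$ or $g$ is uniformly close to $f(B)$. They are also {\em local}, in the following sense. For each $D$ there is a uniform integer $\rho=\rho(D)$ such that the coefficients of $f_*z$ at distance at most $D+1$ from $f(p)$ depend only on the part of $z$ in the $\rho$-ball about $p$. So if $c$, $e$ or $g$ is within $D$ of $f(p)$, the corresponding function depends only on the edges of $\gamma$ in the $\rho$-ball of $T$ about the horocycle of $p$. It vanishes when there are no such edges.

Part (1) of the next lemma is the full support argument of \cite[Lemma 4.1]{TW}. Part (2) asks where a compactly supported cohomology class can be represented, an idea which appears in Kleiner's mobility sets; see \cite{Mg1}.

\begin{lemma}\label{lem:support}\
\begin{enumerate}
\item There is a uniform $R$ such that every point of $f(B)$ is within $R$ of an active cell.
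\item Let $\theta$ be a function which is not identically zero. The cells $c$ with $\chi_c=\theta$ and the edges $e$ with $\psi_e=\theta$ lie in a finite neighborhood of $f(\langle b\rangle)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $Z\subset Y$ be the subcomplex formed by the cells occurring in the image of $f_*$. Send each vertex of $Z$ to a point of $B$ whose image is nearest to it. As $Y_B$ is contractible and cocompact, this extends to a chain map $\bar f_*$ from $Z$ to $Y_B$ with uniform bounds. For the same reason, there is a uniformly bounded chain homotopy $\mathcal H$ between $\bar f_*f_*$ and the identity in degrees $0$ and $1$.

For a $2$-cell $c$, the chain $\bar f_*f_*c+c+\mathcal H\partial c$ is a finite $2$-cycle in $Y_B$, and so is zero. Summing over a hyperplane gives $\bar f_*f_*Q_\gamma=Q_\gamma$. Hence the support of $f_*Q_\gamma$ comes uniformly close to $f(p)$ for each vertex $p$ of $Q_\gamma$. Every point of $B$ lies on a hyperplane.

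(2) Each such cell or edge is uniformly close to some $f(p)$. So, for a uniform $\rho$, the function $\theta$ is local to the $\rho$-ball about the horocycle $t$ of $p$. Suppose that two horocycles $t,t'$ arising in this way satisfy $d(t,t')>2\rho+2$. Choose $\gamma$ with $\theta(\gamma)=1$. Every vertex of $T$ has valence at least $3$, so we can alter $\gamma$ outside the ball about $t$ to make it miss the ball about $t'$. The value of $\theta$ on the new geodesic is then both $1$ and $0$.

Thus only finitely many horocycles arise, and each is parallel to $\langle b\rangle$.
\end{proof}

\begin{lemma}[The case without corners]\label{lem:nocorners}
If $f$ has no corners, then all active cells lie in one block, and the horocycles of this block are parallel to $f(\langle b\rangle)$.
\end{lemma}

\begin{proof}
A line contained in a finite neighborhood of $f(\langle b\rangle)$ is parallel to it, because a coarse embedding $\Z\to\Z$ is coarsely onto.

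Each $f_*Q_\gamma$ is a cycle without corners. By lemma \ref{lem:corners}(1), the function $\psi_e$ is the same for all edges $e$ of a line $\lambda$; call it $\psi_\lambda$. We claim that $\psi_\lambda=0$.

Suppose not, and let $\lambda$ be vertical in $v$ and a horocycle in $u$. By lemma \ref{lem:support}(2), every line $\lambda'$ with $\psi_{\lambda'}\neq0$ is parallel to $f(\langle b\rangle)$, and hence to $\lambda$. By lemma \ref{lem:int}(1), it is a horocycle of $u$. Only one edge of $X$ joins $v$ to $u$, so $\lambda$ is the only vertical line of $v$ on which $\psi$ is nonzero.

Take an edge $e$ of $\lambda$. One of the two cells of $Y_v$ containing $e$ is active; call it $c$. Follow the strip of $c$ away from $e$. We never cross $\lambda$ again, so every cell of this half-strip carries the function $\chi_c$. By lemma \ref{lem:support}(2), the half-strip lies in a finite neighborhood of $f(\langle b\rangle)$, and hence of $\lambda$. But it contains half of a horocycle of $v$, so lemma \ref{lem:int}(1) says that $\lambda$ is a horocycle of $v$. This contradiction proves the claim.

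It follows that $\chi_c$ is constant along every strip of every block. By lemma \ref{lem:support}(2), a block containing an active cell has a horocycle parallel to $f(\langle b\rangle)$. There is at least one such block by lemma \ref{lem:support}(1), and at most one by lemma \ref{lem:int}(1).
\end{proof}

\begin{corollary}\label{cor:local}
There is a uniform $R_1$ with the following property. If $f$ has no corner within $R_1$ of $f(p)$, then all active cells within $R+LD_0$ of $f(p)$ lie in one block.
\end{corollary}

\begin{proof}
Otherwise there are counterexamples $(f_j,p_j)$ for $R_1=j$, all with the same control and the same bounds on their chain maps. Translate so that $p_j=1$ and $f_j(1)=1$. After passing to a subsequence, the maps and chain maps are eventually constant on each cell, and define a limit with the same bounds.

By locality, each of the functions $\chi_c$ and $\nu_g$ is eventually equal to the corresponding function for the limit. The limit therefore has no corners, but has active cells in two different blocks. This contradicts lemma \ref{lem:nocorners}.
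\end{proof}

Call $p\in B$ {\em good} if $f$ has no corner within $R_1$ of $f(p)$, and {\em bad} otherwise. The {\em label} of a good point is the block given by corollary \ref{cor:local}. By lemma \ref{lem:support}(1), a point with label $v$ maps into $N_R(v)$, and good points at distance at most $D_0$ have the same label.

\begin{lemma}[Bad points are sparse]\label{lem:sparse}
There is a uniform $C$ such that, if $I$ has width $W\geq2$ at $t$, then at most $C\log^2W$ of the points $p(t,x)$ with $x\in I$ are bad.
\end{lemma}

\begin{proof}
Let $\rho=\rho(R_1)$. For each of these bad points $p$, choose a corner $g_p$ within $R_1$ of $f(p)$ and a geodesic $\gamma_p$ with $\nu_{g_p}(\gamma_p)=1$. Only the part of $\gamma_p$ in the $\rho$-ball about $t$ matters, and every vertex of $T$ has at least two neighbors above it. We may therefore take the $\gamma_p$ from a list of uniformly bounded size, consisting of geodesics both of whose ends ascend monotonically after leaving this ball.

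Fix $\gamma$ in the list. Enlarge $I$ by a uniform width to an interval $I'$ such that the $\rho$-balls about our points lie in $T\times I'$. Since widths shrink by the factor $\kappa$ at each ascending step, $\gamma$ has a segment $\gamma_0$ of length $O(\log W)$ which contains its part in the ball and ends at two vertices where $I'$ has width at most $1$.

Let $z$ be the sum of the $2$-cells of $\gamma_0\times\R$ which meet $\gamma_0\times I'$. Its boundary has a uniformly bounded number of edges over each vertex and each edge of $\gamma_0$. So $|\partial f_*z|\leq L|\partial z|=O(\log W)$. By lemma \ref{lem:corners}(2), the chain $f_*z$ has $O(\log^2W)$ corners.

If $\gamma_p=\gamma$, then $z$ agrees with $Q_\gamma$ on the $\rho$-ball about $p$, so $g_p$ is one of these corners. Each vertex of $Y$ is $g_p$ for a uniformly bounded number of points $p$. Summing over the list proves the lemma.
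\end{proof}

\subsection{Blocks are preserved}

Let $\omega_t(x)$ be the label of $p(t,x)$, left undefined if that point is bad. The function $\omega_t$ is constant on any interval on which it is defined. If $t$ and $t'$ are adjacent, then $\omega_t$ and $\omega_{t'}$ agree wherever both are defined.

If $I$ has width $W\geq 2$ at $t$, lemma \ref{lem:sparse} shows that $\omega_t$ is undefined on a fraction at most $C\log^2W/W$ of $I$. Along a monotone path in $T$, the widths of $I$ form a geometric progression. Summing these fractions, we obtain a uniform $\ell\geq2$ with the following property.

\begin{itemize}
\item[(A)] Suppose that $t$ and $t'$ are joined by a monotone path, and that $I$ has width at least $\ell$ at both. Then $\omega_t$ and $\omega_{t'}$ are defined and equal on at least $9/10$ of $I$.
\end{itemize}

A {\em patch} at $t$ is an interval of width $\ell$ on which $\omega_t$ is defined. It has a single label. In an interval of width $W\geq2$, the part not covered by patches contained in it has total width at most $(\ell+1)(C\log^2W+1)$. So there is a uniform $W_0\geq\ell$ with the following property.

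\begin{itemize}
\item[(B)] If $I$ has width at least $W_0$ at $t$, then the patches at $t$ contained in $I$ cover at least $9/10$ of $I$.
\end{itemize}

A {\em transition} at $t$ is an interval of width at most $3W_0$ containing two patches with different labels. Any interval containing two patches with different labels contains a transition. To see this, cut the gap between them into pieces of width $W_0$ and a shorter remainder, choose a patch in each full piece, and compare consecutive patches.

\begin{lemma}[Transitions double]\label{lem:double}
There is a uniform $d$ such that, if $J$ is a transition at $t$ and $t^*$ is reached from $t$ by $d$ descending steps, then $J$ contains two disjoint transitions at $t^*$.
\end{lemma}

\begin{proof}
Let $I,I'\subset J$ be patches at $t$ with labels $v\neq w$. Take $d$ large enough that $\ell\kappa^d\geq100W_0$. Unless we say otherwise, widths and patches are now taken at $t^*$. The intervals $I$ and $I'$ have width $\ell\kappa^d$. By (A) and (B), at least $8/10$ of $I$ is covered by patches in $I$ with label $v$, and at least $8/10$ of $I'$ by patches in $I'$ with label $w$. So $J$ contains a transition $J_0$ at $t^*$.

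Suppose that every transition at $t^*$ in $J$ meets $J_0$. We will bound $d$. Let $x_0$ be the midpoint of $J_0$, and let $J_1$ be the closed interval of width $9W_0$ centered at $x_0$. A component of $J\setminus J_1$ contains no transition, so all patches in it have the same label. The patches meeting $J_1$ cover a width of at most $11W_0$. It follows that $J\setminus J_1$ has two components, each of width at least $\ell\kappa^d/2$, and that their patches have labels $v$ and $w$ respectively.

Let $N$ be the largest integer with $W_0\kappa^N\leq\ell\kappa^d/2$. Let $t'$ be any vertex reached from $t^*$ by at most $N$ ascending steps. Consider the two intervals adjacent to $J_1$ which have width $W_0$ at $t'$. They lie in the two components of $J\setminus J_1$. By (B), $\omega_{t^*}$ equals $v$ on $9/10$ of one of them and $w$ on $9/10$ of the other. By (A), $\omega_{t'}$ takes the value $v$ somewhere on the first and $w$ somewhere on the second.

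The width of $J_1$ at $t'$ is at most $9W_0$. Hence $p(t',x_0)$ is uniformly close to points with labels $v$ and $w$, and
$$f(p(t',x_0))\in N_r(v)\cap N_r(w)$$
for a uniform $r$, independent of $d$ and $t'$. By lemma \ref{lem:int}(2), all these points are uniformly close to a single line.

Projecting to that line, and identifying it with $\Z$, we get a map from the set of vertices $t'$ to $\Z$. It is uniformly finite-to-one, because $f$ is a coarse embedding, and it sends adjacent vertices uniformly close together. There are at least $2^N$ vertices $t'$, and the image has diameter $O(N)$. This gives a uniform bound on $N$, and hence on $d$.
\end{proof}

\medskip
\noindent{\it Proof of Theorem \ref{thm:blocks}.}
Suppose that $J$ is a transition at some vertex. Apply lemma \ref{lem:double} repeatedly along a descending ray. After $jd$ steps, $J$ contains $2^j$ disjoint transitions, and each contains a bad point between its two patches. But $J$ has width at most $3W_0\kappa^{jd}$ there, so lemma \ref{lem:sparse} allows only $O(j^2)$ bad points. For large $j$ this is a contradiction.

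So there are no transitions, and all patches at a given vertex have the same label. Applying (A) and (B) to a long interval shows that adjacent vertices give the same label. Hence all patches have one label $v$. By (B), every point of $B$ is uniformly close to a point with this label, so $f(B)$ lies in a uniform neighborhood of $v$.

Now move $f$ a bounded distance so that it takes values in $v$, and choose its chain map to take values in $Y_v$. Every $\varphi_e$ vanishes on a $2$-cycle in $Y_v$, so the new map has no corners. By lemma \ref{lem:nocorners}, the horocycles of $v$ are parallel to $f(\langle b\rangle)$. Uniqueness follows from lemma \ref{lem:int}(1).
\qed

\subsection{Maps between Higman groups}

We can now put the blocks together.

\medskip
\noindent{\it Proof of Theorem \ref{thm:embed}.}
Apply theorem \ref{thm:blocks} to each block $u$ of $H$. We obtain a block $f_\#u$ of $H'$ whose horocycles are parallel to the images of the horocycles of $u$. Moreover $f(u)\subset N_r(f_\#u)$ for a uniform $r$.

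The map $f_\#$ is injective. Indeed, if $f_\#u=f_\#u'$, then the horocycles of $u$ and $u'$ are parallel, so $u=u'$ by lemma \ref{lem:int}(1).

Suppose that $v\to u$. Some horocycle of $u$ lies in $v$, so the horocycles of $f_\#u$ lie in finite neighborhoods of $f_\#v$. Since $f_\#v\neq f_\#u$, lemma \ref{lem:int}(1) gives $f_\#v\to f_\#u$. Thus $f_\#$ embeds the directed $1$-skeleton of $X$ in that of $X'$.

The boundary of a face of $X$ is a directed loop of length $k$. Each directed edge of $X'$ lowers the index of a block by one modulo $k'$. Hence $k'$ divides $k$.

Assume now that $k=k'$. Since $X$ is connected, $f_\#$ shifts all indices by the same amount $s$. Renumber the generators of $H'$ so that $s=0$. By lemma \ref{lem:face} there is a map $F:H\to H'$ with
$$f_\#(gB_i)=F(g)B'_i\qquad\text{for all $g$ and $i$.}$$
By \eqref{eq:int}, $F$ is injective and carries each coset of $\langle a_i\rangle$ into a coset of $\langle a_i'\rangle$. The element $F(g)^{-1}f(g)$ lies in $\bigcap_iN_r(B_i')$, which is finite by \eqref{eq:int} and lemma \ref{lem:cosets}. So $F$ is a uniform distance from $f$.

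Define integers $P_i(g,j)$ by
$$F(ga_i^j)=F(g)(a_i')^{P_i(g,j)}.$$
Each map $j\mapsto P_i(g,j)$ is a coarse embedding $\Z\to\Z$ with uniform control, and hence a quasi-isometry with uniform constants.

Let $j\geq1$, let $E$ be a multiple of $m_i^j$, and put $E'=(n_i/m_i)^jE$. Then $ga_i^ja_{i+1}^E=ga_{i+1}^{E'}a_i^j$. Applying $F$ to both sides and using \eqref{eq:affine} in $B_i'$ gives
\begin{equation}\label{eq:quad}
P_{i+1}(g,E')=(n_i'/m_i')^{P_i(g,j)}\,P_{i+1}(ga_i^j,E).
\end{equation}

We use this identity twice. First fix $j$ and take $E$ large. The two values of $|P_{i+1}|$ are within uniform factors of $|E'|$ and $|E|$. So $|n'_i/m'_i|^{P_i(g,j)}$ is within a uniform factor of $|n_i/m_i|^j$. That is,
$$P_i(g,j)=\beta_ij+O(1),\qquad\text{where}\quad\beta_i=\frac{\log|n_i/m_i|}{\log|n'_i/m'_i|}>0.$$
This holds for every $i$. It extends to negative $j$, since $P_i(g,-j)=-P_i(ga_i^{-j},j)$.

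Next take $j=1$ in \eqref{eq:quad}, and apply the last estimate to the index $i+1$. Dividing by $\beta_{i+1}E$ and letting $E\to\infty$, we find that
$$n_i/m_i=(n_i'/m_i')^{P_i(g,1)}.$$
Therefore $P_i(g,1)$ is a positive integer $p_i$ which does not depend on $g$. So $F(ga_i)=F(g)(a_i')^{p_i}$ for all $g$ and $i$, and $\iota(g)=F(1)^{-1}F(g)$ is the required homomorphism.

Finally, put $\Pi(H)=\prod_i|n_i/m_i|$. We have shown that $\Pi(H)\geq\Pi(H')$, with equality only if every $p_i$ is $1$. In that case $\iota$ is an isomorphism and $f$ is a quasi-isometry. This applies in particular when $H=H'$.
\qed

\medskip
\noindent{\it Proof of Theorem \ref{thm:class}.}
Apply theorem \ref{thm:embed} to a quasi-isometry $H\to H'$ and to its coarse inverse. We get $k=k'$ and $\Pi(H)=\Pi(H')$. So $\iota$ is an isomorphism with $\iota(a_i)=a'_{i+s}$. By Britton's lemma, $m_i$ is the least $j>0$ for which $a_ia_{i+1}^ja_i^{-1}$ is a power of $a_{i+1}$, and that power is $n_i$. Hence $(m_i,n_i)=(m'_{i+s},n'_{i+s})$. Conversely, if the data agree up to a shift, then the groups are isomorphic.
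\qed

\subsection{Description of the quasi-isometry group}

The same argument, with $H'=H$, identifies $QI(H)$.

\medskip
\noindent{\it Proof of Theorem \ref{thm:QI}.}
By theorem \ref{thm:embed} and the preceding proof, a quasi-isometry of $H$ is a uniform distance from an element of $H\rtimes\Sigma$.

Suppose that an element of $H\rtimes\Sigma$ is a bounded distance from the identity. It carries each horocycle to a parallel one, so by lemma \ref{lem:int}(1) it preserves each block. Its component in $\Sigma$ is therefore trivial, and its component in $H$ lies in $\bigcap_iB_i=\{1\}$.
\qed

\section{Rigidity}

It remains to describe the groups quasi-isometric to $H$.

\medskip
\noindent{\it Proof of Theorem \ref{thm:rigid}.}
Let $\phi:\Gamma\to H$ be a quasi-isometry with coarse inverse $\bar\phi$. For $y\in\Gamma$, the map $g\mapsto\phi(y\bar\phi(g))$ is a quasi-isometry of $H$ with constants independent of $y$. Its class in $QI(H)$ depends homomorphically on $y$. Theorem \ref{thm:QI} thus gives a homomorphism $\Phi:\Gamma\to H\rtimes\Sigma$, and the distance from $\Phi(y)\cdot\phi(1)$ to $\phi(y)$ is bounded independently of $y$.

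Since $\phi$ is proper, the kernel $E$ of $\Phi$ is finite. Since $\phi$ is coarsely onto, $\Phi(\Gamma)$ has a coarsely dense orbit in $H$. The action of $H\rtimes\Sigma$ on $H$ has finite stabilizers, so $\Phi(\Gamma)$ has finite index.

Now suppose that every $(m_i,n_i)$ is $(1,2)$. Higman's argument \cite{Hi}, which works for every $k$, shows that $H$ has no proper subgroup of finite index. So $\Phi(\Gamma)=H\rtimes\Sigma_0$ for some subgroup $\Sigma_0$ of $\Z/k$, and $\Gamma_0=\Phi^{-1}(H)$ is normal of index dividing $k$.

The centralizer of $E$ in $\Gamma_0$ has finite index, so it maps onto $H$. It is a central extension of $H$ by the center of $E$. The exponent sum matrix of the presentation of $H$ is invertible over $\Z$, so $H_1(H;\Z)=H_2(H;\Z)=0$ and every central extension of $H$ splits. Hence $\Gamma_0\cong E\times H$.

If $\Gamma$ is torsion-free, then $E$ is trivial and $\Gamma\cong H\rtimes\Sigma_0$. Thus $\Sigma_0$ is trivial as well, and $\Gamma\cong H$.
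\qed

\end{document}
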